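\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\QD}{\mathcal{QD}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\AH}{\mathit{AH}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Deformation spaces are not locally connected]{Bers compactifications and deformation spaces of hyperbolic $3$-manifolds are not locally connected}
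\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of discrete and faithful representations of a compact hyperbolizable $3$-manifold fails to be locally connected whenever the manifold has a boundary component of genus at least two. The same holds for the closure of the quasi-isometric deformation space of every non-elementary convex co-compact hyperbolic $3$-manifold with non-empty boundary, and for every Bers compactification of a Teichm\"uller space of finite complex dimension at least two. In particular, such a Bers compactification is never a closed ball, and no open subset of its boundary is a manifold.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a convex co-compact hyperbolic $3$-manifold, always assumed to be oriented, non-compact and non-elementary, and let $\QD(M)$ be the space of its quasi-isometric deformations. This space is an open cell, and by now it is well understood. It is parametrized by the conformal structure at infinity, by the metrics on surfaces of constant Gaussian curvature \cite{Lab92,Sch06}, and by the metric on the boundary of the convex core \cite{DS26}. Using gradient flows in the first two systems of coordinates, Bridgeman, Brock, and Bromberg \cite{BBB19} and Mazzoli \cite{Maz23} determined the infima over $\QD(M)$ of the renormalized volume $V_R$ and of the dual volume $V_C^*$ of the convex core, respectively. When $M$ is acylindrical, all the flow lines of $V_R$ converge to the structure whose convex core has totally geodesic boundary \cite{BBV21}.

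Here we look in the opposite direction, and we ask how the cell closes up. Taking holonomies maps $\QD(M)$ to the space $\AH(M)$ of conjugacy classes of discrete and faithful representations $\pi_1 M \to \PSL_2(\C)$. We denote by $\overline{\QD}(M)$ the closure of the image. A subset of $\AH(M)$ is said to \emph{self-bump} at a point of its closure if it meets every sufficiently small neighborhood of that point in a disconnected set. We will prove

\begin{theoremx}\label{thm:A}
Let $N$ be a compact oriented $3$-manifold with hyperbolizable interior and with a boundary component of genus at least two. Then $\AH(N)$ is not locally connected. Moreover, for every convex co-compact hyperbolic $3$-manifold $M$, the space $\overline{\QD}(M)$ is not locally connected, and the image of $\QD(M)$ self-bumps.
\end{theoremx}

There is no assumption on compressing disks or essential annuli. For instance, Theorem \ref{thm:A} applies to all acylindrical manifolds, and to the closure of the Schottky space of any rank $\geq 2$.

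The phenomenon persists if we deform only one end of the manifold. The classical case is the \emph{Bers slice} $\B_Y$, the space of quasi-Fuchsian manifolds with a fixed conformal structure $Y$ on one end. Bers \cite{Ber70} realized it as a bounded domain in a space of holomorphic quadratic differentials, so that its closure is a compactification of Teichm\"uller space. A long-standing question, usually traced back to Bers, asks whether this compactification is a closed ball bounded by a sphere. Minsky \cite{Min99} proved that it is for the once-punctured torus, where the complex dimension is one. In higher dimension the answer is always negative.

\begin{theoremx}\label{thm:B}
Let $Y$ be a Riemann surface of genus $g$ with $p$ punctures, where $3g-3+p \geq 2$. There is a dense subset of the Bers boundary $\partial \B_Y$ at each point of which $\B_Y$ self-bumps, and neither $\overline{\B}_Y$ nor $\partial \B_Y$ is locally connected. In particular, $\overline{\B}_Y$ is not homeomorphic to a closed ball, and no non-empty open subset of $\partial \B_Y$ is a topological manifold.
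\end{theoremx}

The closest earlier results are due to Bromberg and Magid:

\begin{theorem*}[\cite{Bro11}, \cite{Mag12}]
The space of Kleinian punctured torus groups is not locally connected. The same is true of $\AH(S \times [0,1])$ for every closed surface $S$ of genus at least two.
\end{theorem*}

Bromberg conjectured that this failure of local connectivity is the general rule, and that it extends to Bers slices of dimension greater than one (see \cite{Bro11} and the survey \cite{Can10}). Theorems \ref{thm:A} and \ref{thm:B} confirm these predictions.

The arguments of Bromberg and Magid, like the self-bumping theorems of McMullen \cite{McM98} and of Bromberg and Holt \cite{BH01}, are based on the wrapping construction of Anderson and Canary \cite{AC96}. This construction requires an essential annulus, and it cannot be carried out within a Bers slice. To our knowledge, no Bers slice and no deformation space of an acylindrical manifold was known to self-bump. On the other hand, Brock, Bromberg, Canary, and Minsky \cite{BBCM11} showed that, for closed boundary surfaces, these spaces do not self-bump and have locally connected closure at maximal cusps and at points without parabolic elements (see also \cite{BBCLM19}). The points that we construct lie between these two extremes, and they accumulate at every maximal cusp.

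A Hausdorff continuous image of a compact locally connected space is locally connected, and $\AH(M)$ is compact when $M$ is acylindrical \cite{Thu86}. Therefore, for such $M$, \emph{no} parametrization of $\QD(M)$ by an open ball extends continuously to the closed ball. This applies to all the coordinates recalled above, whichever ball compactification of Teichm\"uller space is chosen. We will also see in Corollary \ref{cor:volume} that, for incompressible boundary, local connectivity already fails in the closure of a sublevel set of the dual volume.

\vspace{1em}

The general mechanism of the proof is Bromberg's. Near a representation at which a curve $\gamma$ is parabolic, the quantity $2\pi i/L$, where $L$ is the complex length of $\gamma$, behaves like a coordinate in which the Dehn twist along $\gamma$ is a translation. If a bounded piece of the deformation space is isolated in this coordinate, then its translates form the teeth of a comb, and they accumulate on the locus where $\gamma$ is parabolic. The problem is to find such a piece without wrapping.

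We find it in the Maskit embeddings of the twice-punctured torus and of the five-times-punctured sphere, which are domains in $\C^2$. Near a point at which two disjoint curves $\beta_1, \beta_2$ are parabolic, each of the conditions ``$\beta_j$ is elliptic'' cuts a slit in every coordinate line $\C \times \{x_2\}$. For an explicit choice of $\beta_1, \beta_2$ the slits are straight and not parallel, and for suitable $x_2$ they cross near their tips. Together with a third segment, along which Shimizu's inequality fails, they bound a triangle. In the case of the torus this triangle is almost equilateral. No discrete torsion-free group lies on its sides, while Dehn filling produces Kleinian groups in its interior. Since Maskit embeddings appear as geometric limits near the maximal cusps of any deformation space, this one computation applies to all manifolds.

\subsection*{Outline of the paper}
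Section \ref{sec:prelim} fixes the notation and states the results that we quote, the main one being the Dehn filling theorem for geometrically finite manifolds. In Section \ref{sec:approx} we use it to approximate cusped representations, with control on the traces. Section \ref{sec:maskit} contains the construction of the triangle (Proposition \ref{prop:island}), which is the main new ingredient. In Section \ref{sec:proof} we prove a general statement on pared manifolds (Theorem \ref{thm:main}), and we deduce Theorems \ref{thm:A} and \ref{thm:B} from it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pared manifolds}
A \emph{pared manifold} is a pair $(N,A)$, where $N$ is a compact oriented irreducible $3$-manifold whose fundamental group is not virtually abelian, and $A \subset \partial N$ is a disjoint union of incompressible annuli and tori with the following properties. Every non-cyclic abelian subgroup of $\pi_1 N$ is conjugate into a component of $A$, and every $\pi_1$-injective map $(S^1 \times [0,1], S^1 \times \{0,1\}) \to (N,A)$ is homotopic into $A$ as a map of pairs.

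A \emph{uniformization} of $(N,A)$ is a discrete, faithful and geometrically finite representation $\rho \colon \pi_1 N \to \PSL_2(\C)$ that is induced by an orientation-preserving homeomorphism
\[
N \setminus A \longrightarrow (\Hyp^3 \cup \Omega_\rho)/\rho(\pi_1 N),
\]
where $\Omega_\rho$ is the domain of discontinuity. By Thurston's hyperbolization theorem and the Ahlfors--Bers theory, every pared manifold has a uniformization, and the marked conformal structure of finite type induced on $\partial N \setminus A$ can be prescribed arbitrarily (see e.g. \cite[Chapter 7]{CM04}).

We denote by $\AH(N,A)$ the space of conjugacy classes of discrete and faithful representations that send the non-trivial elements carried by $A$ to parabolics. It is a closed subset of the character variety, hence it is locally compact and metrizable. Convergent sequences in $\AH(N,A)$ have convergent representatives. If $A$ consists only of tori, then $\AH(N,A) = \AH(N)$.

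We say that a space is \emph{locally connected at a point} if this point has arbitrarily small connected neighborhoods, not necessarily open.

\subsection{Slices and cusps}\label{subsec:slices}
Let $S$ be a component of $\partial N \setminus A$, of genus $g$ and with $p$ punctures, and set $\xi(S) = 3g-3+p$. A \emph{multicurve} in $S$ is a possibly empty family of disjoint, pairwise non-isotopic, essential and non-peripheral simple closed curves. We use the same letter for a multicurve and for its regular neighborhood. A multicurve $P$ is \emph{pinchable} if $(N, A \cup P)$ is pared.

Fix a marked conformal structure $Y$ on $\partial N \setminus (A \cup S)$. For a pinchable $P$, we let $\B(P) \subset \AH(N,A)$ be the set of uniformizations of $(N, A \cup P)$ that induce $Y$. We call $\B = \B(\varnothing)$ the \emph{slice} determined by $S$ and $Y$, and we write $\overline{\B}$ for its closure in $\AH(N,A)$. If $P$ is a pants decomposition of $S$, an element of $\B(P)$ is a \emph{maximal cusp} of the slice.

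Let $\overline{S}$ be the compact surface with interior $S$. If $P$ and $Q$ are multicurves with no isotopy class in common, then
\[
S(P,Q) = \big(\overline{S} \times [0,1], \ \partial \overline{S} \times [0,1] \, \cup \, P \times \{0\} \, \cup \, Q \times \{1\}\big)
\]
is a pared manifold. The slices of $S(\varnothing,\varnothing)$ are the Bers slices $\B_Y$. The Bers embedding identifies $\overline{\B}_Y$ homeomorphically with the closure of a bounded domain of $\C^{\xi(S)}$ \cite{Ber70}, and by a theorem of McMullen \cite{McM91} maximal cusps are dense in $\partial \B_Y$.

The next standard fact is obvious for Bers slices, and it is needed only for general $N$.

\begin{lemma}\label{lem:pinchable}
If $\xi(S) \geq 1$, then $S$ has a pinchable pants decomposition.
\end{lemma}

\begin{proof}
A measured lamination $\lambda$ on $\partial N$ is \emph{doubly incompressible} if there is $\eta > 0$ such that $i(\lambda, \partial E) \geq \eta$ for every essential disk or annulus $E$ in $N$. This is an open condition \cite{Lec06b}. Since $\xi(S) \geq 1$, the pair $(N,A)$ has a uniformization with $3$-dimensional convex core. Its bending lamination, which includes the cores of the annuli of $A$ with weight $\pi$, is doubly incompressible \cite{BO04,Lec06a}.

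Weighted pants decompositions are dense among the measured laminations of $\partial N \setminus A$. Hence there is a pants decomposition $P'$ of $\partial N \setminus A$ such that the boundary of every essential disk or annulus has positive intersection number with $P'$ or with the core of an annulus of $A$. By Dehn's lemma and the annulus theorem \cite{CF76}, the pair $(N, A \cup P')$ is pared. So is $(N, A \cup (P' \cap S))$.
\end{proof}

\subsection{Parabolic elements and their limits}
For $x \in \C$ we set
\[
U(x) = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}, \qquad V(x) = \begin{pmatrix} 1 & 0 \\ x & 1 \end{pmatrix},
\]
and we do not distinguish a matrix from its class in $\PSL_2(\C)$. The group $G = \langle U(2), V(2) \rangle$ is the principal congruence subgroup of level two, which is normal in $\PSL_2(\Z)$.

For a non-zero vector $u \in \C^2$, let $E_u$ be the parabolic element $v \mapsto v + 2 \det(u,v)\, u$. We have $E_{(1,0)} = U(2)$, $E_{(0,d)} = V(-2d^2)$, and $h E_u h^{-1} = E_{hu}$ for $h \in \mathrm{SL}_2(\C)$. In particular, $G$ contains $E_u$ for every primitive $u \in \Z^2$. Shimizu's lemma \cite[II.C]{Mas88} implies that, if $U(a)$ and $V(c)$ lie in a discrete group, then $ac = 0$ or $|ac| \geq 1$. After a conjugation, this reads
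\begin{equation}\label{eq:shimizu}
0 < |\det(u,v)| < \tfrac12 \quad \Longrightarrow \quad \langle E_u, E_v \rangle \text{ is not discrete.}
\end{equation}

We will use two classical facts on geometric limits, for which we refer to J{\o}rgensen and Marden \cite{JM90}. The first is that, if $\rho_k \to \rho$ is a convergent sequence of discrete and faithful representations of $\pi_1 N$, then the limits of all convergent sequences $h_k \in \rho_k(\pi_1 N)$ form a discrete and torsion-free group. The second is the following.

\begin{lemma}\label{lem:powers}
Let $h_k \to U(2)$ in $\PSL_2(\C)$, with $\tr^2 h_k = 4\cos^2(\pi/z_k)$ for some complex numbers $z_k \to \infty$. If $n_k \in \Z$ and $z_k - n_k \to \omega \in \C$, then $h_k^{-n_k} \to U(2\omega)$. The same holds with $V$ in place of $U$.
\end{lemma}

\begin{proof}
Write $U(2) = \exp X$ with $X$ nilpotent. The exponential map is a local diffeomorphism at $X$, so $h_k = \exp X_k$ with $X_k \to X$. For large $k$ the eigenvalues of $X_k$ are $\pm \pi i/z_k$, and $\exp(z_k X_k)$ is trivial in $\PSL_2(\C)$. Therefore $h_k^{-n_k} = \exp((z_k - n_k) X_k)$, which converges to $\exp(\omega X) = U(2\omega)$.
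\end{proof}

\subsection{Dehn filling}
Let $\hat\rho$ be a uniformization of a pared manifold $(\hat N, \hat A)$. Let $T_1, \dots, T_d$ be some of the tori of $\hat A$, and choose a basis $(m_j, s_j)$ of $\pi_1 T_j$. We can write $\hat\rho(s_j) = \exp X_j$ and $\hat\rho(m_j) = \exp(\omega_j X_j)$, with $X_j$ nilpotent. The number $\omega_j \in \C \setminus \R$ is the \emph{shape} of the cusp. For $n \in \Z^d$, we write $n \to \infty$ to mean that $\min_j |n_j| \to \infty$.

\begin{theorem}[Dehn filling]\label{thm:filling}
If $\min_j |n_j|$ is large enough, then the manifold obtained by filling each $T_j$ along $m_j s_j^{n_j}$, with paring locus $\hat A \setminus \bigcup_j T_j$, has a uniformization with the same marked conformal boundary as $\hat\rho$. The induced representations $\hat\rho_n$ of $\pi_1 \hat N$ converge, up to conjugation, to $\hat\rho$ as $n \to \infty$, and
\begin{equation}\label{eq:filling}
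\tr^2 \hat\rho_n(s_j) = 4 \cos^2 (\pi/z_{j,n}), \qquad z_{j,n} = n_j + \omega_j + o(1).
\end{equation}
\end{theorem}

In finite volume this is Thurston's theorem \cite{Thu79}. For geometrically finite manifolds, see Bonahon and Otal \cite{BO88} and Bromberg \cite{Bro04,Bro11}. The filling theorem of Futer, Purcell, and Schleimer \cite{FPS22} covers the present generality: it allows cusps of both ranks, it preserves the end invariants, and it provides almost isometric embeddings of the thick parts, which give the convergence.

Relation \eqref{eq:filling} is a restatement of Thurston's Dehn filling equation. Indeed, the complex lengths $u, v \to 0$ of $\hat\rho_n(m_j)$ and $\hat\rho_n(s_j)$ along their common axis, suitably oriented, satisfy $u + n_j v = 2\pi i$ and $u/v \to \omega_j$, and we take $z_{j,n} = 2\pi i/v$.

\section{Some useful approximations}\label{sec:approx}

We keep the notation of Section \ref{subsec:slices}. Here we recall how Dehn filling produces sequences that converge to a point of $\B(P)$ while twisting along $P$. The construction is the one behind the examples of Kerckhoff and Thurston \cite{KT90}, and it is used systematically in \cite{Bro11,Mag12}.

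Let $P = \{\gamma_1, \dots, \gamma_d\}$ be a pinchable multicurve in $S$. Attach a collar $\overline{S} \times [0,1]$ to $N$ along $\overline{S} \times \{0\}$, extend $A$ by $\partial \overline{S} \times [0,1]$, and remove an open tubular neighborhood of $P \times \{0\}$. The resulting manifold $\hat N_P$ is the union of a copy of $N$ and a copy of the collar, glued along $S \setminus P$. It has one new boundary torus $T_j$ for each $\gamma_j$. We let $s_j \in \pi_1 T_j$ be the class of $\gamma_j$, which lies in $\pi_1 N$, and $m_j$ be the meridian, with either orientation.

Given $\rho_0 \in \B(P)$ and a multicurve $Q$ in $S$, a \emph{$Q$-extension} of $\rho_0$ is a uniformization of
\[
\big(\hat N_P, \ A \cup T_1 \cup \dots \cup T_d \cup Q \times \{1\}\big)
\]
that restricts to $\rho_0$ on $\pi_1 N$ and induces $Y$ on $\partial N \setminus (A \cup S)$.

\begin{lemma}\label{lem:extensions}
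Let $\rho_0 \in \B(P)$.
\begin{enumerate}[(a)]
\item The representation $\rho_0$ has a $\varnothing$-extension.
\item If $P$ is a pants decomposition of $S$ and $\sigma$ is a uniformization of $S(P,Q)$, oriented as the collar, then $\rho_0$ has a $Q$-extension whose restriction to the collar is conjugate to $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are instances of the Klein--Maskit combination theorems \cite[Chapter VII]{Mas88}.

For (a), normalize $\rho_0(s_j)$ to be $w \mapsto w+1$. For large $h$, the half-planes $\{\pm \im w \geq h\}$ lie in $\Omega_{\rho_0}$ and are precisely invariant under $\langle s_j \rangle$. They project to disjoint neighborhoods of the two punctures of $S \setminus P$ determined by $\gamma_j$. Adjoin the translation $w \mapsto w + 2ih$, and do the same for every $j$. The new group uniformizes $\hat N_P$. Its conformal boundary is obtained by removing these neighborhoods of the punctures and gluing the resulting circles in pairs. The components other than $S$ are not affected.

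For (b), consider the hyperbolic manifolds of $\rho_0$ and $\sigma$. In both of them, each component of $S \setminus P$ appears as a thrice-punctured sphere in the conformal boundary, and it faces an end bounded by a totally geodesic thrice-punctured sphere. Remove these ends, and glue the corresponding totally geodesic surfaces by the isometries determined by the markings. We can choose the horospherical sections of the cusps so that all their core curves have the same length, and then they match under the gluing. Thus the result is complete and geometrically finite, and the two rank-one cusps of $\gamma_j$ join to form the rank-two cusp $T_j$. The remaining ends are unchanged.
\end{proof}

\begin{proposition}\label{prop:twisting}
Let $\hat\rho$ be a $Q$-extension of $\rho_0 \in \B(P)$, with cusp shapes $\omega_1, \dots, \omega_d$. For $n \in \Z^d$ with $\min_j |n_j|$ large, there is $\rho_n \in \B(Q_n)$, where $Q_n$ is the image of $Q$ under a product of Dehn twists along $P$, such that
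\[
\rho_n \to \rho_0, \qquad \tr^2 \rho_n(s_j) = 4\cos^2(\pi/z_{j,n}), \qquad z_{j,n} = n_j + \omega_j + o(1)
\]
as $n \to \infty$. The conformal boundaries of $\rho_n$ and $\hat\rho$ agree up to the same product of Dehn twists.
\end{proposition}

\begin{proof}
Filling $T_j$ along $m_j s_j^{n_j}$ amounts to attaching the collar to $N$ by the $\pm n_j$-th power of the Dehn twist along $\gamma_j$. Hence the inclusion of $N$ in the filled manifold is homotopic to a homeomorphism. This homeomorphism is the identity on $\partial N \setminus (A \cup S)$, and it maps $S$ to $S \times \{1\}$ by a product of Dehn twists along $P$. It is now enough to apply Theorem \ref{thm:filling} and to restrict $\hat\rho_n$ to $\pi_1 N$.
\end{proof}

\begin{corollary}\label{cor:closure}
We have $\B(P) \subset \overline{\B}$ for every pinchable multicurve $P$. Moreover, given any pants decomposition $Q$ of $S$, every maximal cusp of $\B$ is a limit of maximal cusps whose pants decompositions are images of $Q$ under homeomorphisms of $S$.
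\end{corollary}

\begin{proof}
The first assertion, which is classical \cite{Abi75,Ohs98}, follows from Lemma \ref{lem:extensions}(a) and Proposition \ref{prop:twisting}. For the second, let $P$ be the pants decomposition of the given maximal cusp. After applying a high power of a pseudo-Anosov map to $Q$, we may assume that $P$ and $Q$ have no curve in common. Then $S(P,Q)$ has a uniformization, and we use Lemma \ref{lem:extensions}(b) and Proposition \ref{prop:twisting}.
\end{proof}

\section{A triangle in the Maskit embedding}\label{sec:maskit}

In this section $R$ is either the twice-punctured torus or the five-times-punctured sphere. In each case we specify two pants decompositions $\gamma = \{\gamma_1,\gamma_2\}$ and $\beta = \{\beta_1,\beta_2\}$ with no curve in common, elements $s_1, s_2 \in \pi_1 R$ representing $\gamma_1, \gamma_2$, and a family of representations $\sigma_x$ of $\pi_1 R$, indexed by $x = (x_1,x_2) \in \C^2$, with
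\[
\sigma_x(s_1) = U(2), \qquad \sigma_x(s_2) = V(2).
\]
The parameters $x_1,x_2$ are the usual plumbing coordinates of the Maskit embedding (see Kra \cite{Kra90}, and Series \cite{Ser10} for the torus). We will call $(R,\gamma)$ a \emph{model pair}. To treat the two cases together, we set $\kappa = 2$ for the torus, $\kappa = 1$ for the sphere, and
\[
f_1(x) = x_1 x_2, \qquad f_2(x) = (x_1 - \kappa)(x_2 + \kappa).
\]

\subsection{The twice-punctured torus}
Let $R$ be $\R^2/\Z^2$ with the points $(0,0)$ and $(\frac12,\frac12)$ removed. Let $\gamma_1,\gamma_2$ be the vertical circles, and $\beta_1,\beta_2$ the horizontal circles, with coordinate $\frac14$ and $\frac34$. Choose a base point on $\beta_1 \setminus \gamma$, and let $t$ be the loop $\beta_1$, oriented so that it meets $\gamma_1$ first. Orient $\gamma_1$ and $\gamma_2$ in the same direction, and join them to the base point along the arc of $\beta_1 \setminus \gamma$ that contains it. This defines $s_1$ and $s_2$.

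The group $\pi_1 R$ is free on $s_1,s_2,t$. The two pairs of pants have fundamental groups $\langle s_1, s_2 \rangle$ and $\langle s_1, t s_2 t^{-1} \rangle$, and the punctures are represented by $s_1 s_2^{-1}$ and $s_1 (t s_2 t^{-1})^{-1}$.

The curve $\beta_2$ crosses each $\gamma_j$ once, so it is represented by $s_1^k t s_2^l$ for some $k,l \in \Z$. Since $\beta_1$ and $\beta_2$ cobound a once-punctured annulus, their homology classes differ by $\pm([s_1] - [s_2])$, and $(k,l) = \pm(-1,1)$. Reversing the orientations of both $\gamma_j$ if necessary, we may assume that $\beta_2$ is represented by $s_1^{-1} t s_2$. We define
\[
\sigma_x(t) = U(x_1) V(x_2) = \begin{pmatrix} 1 + x_1 x_2 & x_1 \\ x_2 & 1 \end{pmatrix}.
\]
Then $\sigma_x(s_1^{-1} t s_2) = U(x_1 - 2) V(x_2 + 2)$, and therefore
\begin{equation}\label{eq:trace_torus}
\tr^2 \sigma_x(\beta_j) = \big(2 + f_j(x)\big)^2, \qquad j = 1,2.
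\end{equation}

\subsection{The five-times-punctured sphere}
Let $R$ be the plane with four collinear points removed, and let $p_1, \dots, p_4$ be the standard free generators of $\pi_1 R$, so that $p_1 p_2 p_3 p_4$ goes around the fifth puncture. We set $s_1 = p_1 p_2$ and $s_2 = (p_3 p_4)^{-1}$, and we let $\beta_1$ and $\beta_2$ be the disjoint simple closed curves represented by $p_2 p_3$ and $p_1 p_4$. The group $\pi_1 R$ is also free on $s_1,s_2,p_2,p_3$, and we define
\[
\sigma_x(p_2) = U(-x_1) V(2) U(x_1), \qquad \sigma_x(p_3) = V(x_2) U(-2) V(-x_2).
\]
In $\PSL_2(\C)$ we have $U(2)V(-2) = U(1)V(2)U(-1) = V(1)U(-2)V(-1)$. Since $p_1 = s_1 p_2^{-1}$ and $p_4 = p_3^{-1} s_2^{-1}$, it follows that $\sigma_x(p_i) = E_{u_i}^{-1}$, where
\[
u_1 = (1 - x_1, 1), \quad u_2 = (-x_1, 1), \quad u_3 = (1, x_2), \quad u_4 = (1, x_2 + 1).
\]
These vectors satisfy
\begin{equation}\label{eq:dets}
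\det(u_3,u_2) = 1 + f_1(x), \qquad \det(u_4,u_1) = 1 + f_2(x).
\end{equation}
From $\tr(E_u E_v) = 2 - 4 \det(u,v)^2$ we obtain
\begin{equation}\label{eq:trace_sphere}
\tr^2 \sigma_x(\beta_j) = \big(2 - 4(1 + f_j(x))^2\big)^2, \qquad j = 1,2.
\end{equation}

\subsection{Properties of the parameters}
We say that a representation of $\pi_1 R$ is \emph{admissible} if it sends $s_1$, $s_2$ and the loops around the punctures to parabolics, and if it is injective on the fundamental group of each component of $R \setminus \gamma$.

\begin{lemma}\label{lem:coordinates}
Every admissible representation is conjugate to $\sigma_x$ for a unique $x \in \C^2$, which depends continuously on the representation. If $\sigma_x$ is faithful, then $x_1, x_2 \notin \Z$.
\end{lemma}

\begin{proof}
Let $h$ and $h'$ be non-commuting parabolics such that $h h'^{-1}$ is parabolic. We can conjugate them to $U(2)$ and $V(c)$ with $c \neq 0$, and then $2 - 2c = \pm 2$ forces $c = 2$. The conjugating element is unique and depends continuously on the pair. We first use this fact to normalize the images of $s_1$ and $s_2$. We then apply it to the pair $(s_1, t s_2 t^{-1})$ for the torus, and to the pairs $(s_1,p_2)$ and $(p_3^{-1},s_2)$ for the sphere. Since the centralizers of $U(2)$ and $V(2)$ are $U(\C)$ and $V(\C)$, we obtain the formulae that define $\sigma_x$.

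The two pants groups that meet along $s_1$ have images $G$ and $U(\pm x_1) G\, U(\mp x_1)$. These coincide if $x_1 \in \Z$, and in that case $\sigma_x$ is not faithful. The same argument applies to $s_2$ and $x_2$.
\end{proof}

Given $m_1$ and $m_2$ commuting with the images of $s_1$ and $s_2$, we can modify a representation of $\pi_1 R$ by the substitution
\begin{equation}\label{eq:substitution}
t \mapsto m_1 t m_2, \qquad \text{respectively} \qquad p_2 \mapsto m_1^{-1} p_2 m_1, \quad p_3 \mapsto m_2 p_3 m_2^{-1}.
\end{equation}
If $m_1 = U(a_1)$ and $m_2 = V(a_2)$, this turns $\sigma_b$ into $\sigma_{b+a}$. In particular,
\begin{equation}\label{eq:subgroup}
\sigma_x(\pi_1 R) \subset \big\langle \sigma_b(\pi_1 R), \ U(x_1 - b_1), \ V(x_2 - b_2) \big\rangle \qquad \text{for all } x,b \in \C^2 .
\end{equation}

\begin{lemma}\label{lem:shapes}
Suppose that $R$ is a component of the complement of the paring locus in $\partial N$, and that $\rho_0 \in \B(\gamma)$ restricts to $\sigma_b$ on $\pi_1 R$. Let $\hat\rho$ be an extension of $\rho_0$ whose restriction to the collar is conjugate to $\sigma_x$. Then, for suitable orientations of the meridians, the cusp shapes $\omega = (\omega_1,\omega_2)$ satisfy $x = b + 2\omega$.
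\end{lemma}

\begin{proof}
Inside $\hat N_\gamma$, the copy of $R$ that lies in $N$ and the one that lies in the collar share the pairs of pants, and they pass on opposite sides of each torus $T_j$. A path that crosses $\gamma_j$ in one copy differs from the corresponding path in the other by a meridian of $T_j$. Thus, for suitable orientations of the meridians $m_j$, the two maps $\pi_1 R \to \pi_1 \hat N_\gamma$ differ by the substitution \eqref{eq:substitution}. Since $\hat\rho(m_1) = U(2\omega_1)$ and $\hat\rho(m_2) = V(2\omega_2)$, the restriction of $\hat\rho$ to the collar is $\sigma_{b + 2\omega}$. The uniqueness in Lemma \ref{lem:coordinates} concludes the proof.
\end{proof}

Let $\D$ be the set of those $x \in \C^2$ for which the group $\sigma_x(\pi_1 R)$ is discrete and torsion-free. We do not require $\sigma_x$ to be faithful. This will allow us to handle compressible boundaries.

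\begin{lemma}\label{lem:forbidden}
A point $x$ does not belong to $\D$ in each of the following cases:
\begin{enumerate}[(i)]
\item $|\im x_1| = \frac{1}{10}$;
\item $R$ is the torus and $f_j(x) \in (-4,0)$ for some $j$;
\item $R$ is the sphere and, for some $j$, either $f_j(x) \in (-2,0) \setminus \{-1\}$ or $0 < |1 + f_j(x)| < \frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\sigma_x(\pi_1 R)$ contains $G$. It also contains $E_{(x_1,1)}$ in the case of the torus, and $E_{(-x_1,1)}$ in the case of the sphere. By \eqref{eq:shimizu}, it is not discrete if $0 < |q x_1 - r| < \frac12$ for some coprime integers $q,r$. Assume (i). If $\re x_1$ is within $\frac25$ of an integer, this inequality holds with $q = 1$. Otherwise $\re x_1$ is within $\frac1{10}$ of a point of $\frac12 + \Z$, and it holds with $q = 2$.

In case (ii) and in the first alternative of (iii), the element $\sigma_x(\beta_j)$ is elliptic by \eqref{eq:trace_torus} and \eqref{eq:trace_sphere}. In the second alternative of (iii), we apply \eqref{eq:shimizu} and \eqref{eq:dets}.
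\end{proof}

\subsection{The triangle}

\begin{proposition}\label{prop:island}
Let $(R,\gamma)$ be a model pair, and give $R \times [0,1]$ either orientation. There exist $x^* \in \C^2$ and a Jordan curve $J \subset \C$ such that:
\begin{enumerate}[(a)]
\item $\sigma_{x^*}$ is a uniformization of $R(\gamma,\varnothing)$;
\item $x_1^*$ lies in the bounded component of $\C \setminus J$;
\item $J \times \{x_2^*\}$ is disjoint from $\D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first locate a maximal cusp. The pared manifold $R(\gamma,\beta)$ has a uniformization, which by Lemma \ref{lem:coordinates} is of the form $\sigma_{x^0}$, with $x_1^0, x_2^0 \notin \Z$. In particular $f_j(x^0) \neq 0$. In the case of the sphere we also have $f_j(x^0) \neq -1$, since otherwise, by \eqref{eq:dets}, two of the generators $p_i$ would have commuting images. As $\beta_1$ and $\beta_2$ are parabolic, relations \eqref{eq:trace_torus} and \eqref{eq:trace_sphere} leave only the possibility
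\[
f_1(x^0) = f_2(x^0) = -2\kappa .
\]
Therefore $x^0 = (\zeta, \zeta - \kappa)$, where $\zeta^2 - \kappa \zeta + 2\kappa = 0$. Explicitly,
\[
\zeta = 1 \pm i\sqrt{3} \quad \text{for the torus}, \qquad \zeta = \tfrac12 (1 \pm i \sqrt{7}) \quad \text{for the sphere}.
\]

Next we perturb $x^0$. We regard $\sigma_{x^0}$ as a maximal cusp of the slice of $R(\gamma,\varnothing)$ determined by $R \times \{1\}$, and we apply Lemma \ref{lem:extensions}(a) and Proposition \ref{prop:twisting} to the multicurve $\beta$. Call $\nu_1, \nu_2 \in \C \setminus \R$ the cusp shapes, and take $n = (\varepsilon_1 k, \varepsilon_2 k)$, where $k \to +\infty$ and the signs $\varepsilon_j = \pm 1$ will be fixed below. We obtain uniformizations $\sigma_{x^k}$ of $R(\gamma,\varnothing)$ with $x^k \to x^0$ and
\[
\tr^2 \sigma_{x^k}(\beta_j) = 4\cos^2(\pi/z_{j,k}), \qquad z_{j,k} = \varepsilon_j k + \nu_j + o(1).
\]
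Solving \eqref{eq:trace_torus} or \eqref{eq:trace_sphere} for $f_j$ near $-2\kappa$, we find
\[
f_j(x^k) = -\kappa \Big( 1 + \cos \frac{\kappa \pi}{2 z_{j,k}} \Big) = -2\kappa + \frac{c}{z_{j,k}^2} + O(k^{-4}), \qquad c = \frac{\kappa^3 \pi^2}{8} > 0 .
\]
Hence
\begin{equation}\label{eq:expansion}
\re f_j(x^k) = -2\kappa + \frac{c}{k^2} + O(k^{-3}), \qquad \im f_j(x^k) = - \frac{2 c \, \varepsilon_j \im \nu_j}{k^3} + o(k^{-3}).
\end{equation}
We choose $\varepsilon_1, \varepsilon_2$ so that, for large $k$, the numbers $\im f_1(x^k)$ and $-\im f_2(x^k)$ are non-zero and have the same sign as $\im \zeta$.

Now we keep the second coordinate equal to $x_2^k$, and we let the first one vary. Consider the affine functions
\[
\phi_1(y) = f_1(y, x_2^k) = y \, x_2^k, \qquad \phi_2(y) = f_2(y, x_2^k) = (y - \kappa)(x_2^k + \kappa).
\]
The sets $\{\im \phi_1 = 0\}$ and $\{\im \phi_2 = 0\}$ are lines through $0$ and $\kappa$, respectively. As $k \to \infty$, they converge to the two distinct lines that join these points to $\zeta$. They are thus uniformly transverse, and they meet at a point $y^k \to \zeta$. The second relation in \eqref{eq:expansion} gives $|y^k - x_1^k| = O(k^{-3})$, and then the first gives
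\[
\phi_j(y^k) = -2\kappa + c\, k^{-2} + O(k^{-3}).
\]
So, for large $k$, the real numbers $\phi_1(y^k)$ and $\phi_2(y^k)$ belong to $(-2\kappa, 0)$. Since $\phi_1(0) = \phi_2(\kappa) = 0$, we conclude that
\begin{equation}\label{eq:sides}
\phi_1 \in (-2\kappa,0) \text{ on the segment } (0,y^k], \qquad \phi_2 \in (-2\kappa,0) \text{ on the segment } (\kappa,y^k].
\end{equation}

Let $\Delta_k$ be the open triangle with vertices $0$, $\kappa$ and $y^k$. On $\Delta_k$, the function $\im \phi_1$ has the sign of $\im \phi_1(\kappa) = \kappa \im x_2^k$, which is the sign of $\im \zeta$. The function $\im \phi_2$ has the sign of $\im \phi_2(0) = -\kappa \im x_2^k$, which is the opposite one. Near the vertex $y^k$, these two conditions define $\Delta_k$. By our choice of $\varepsilon_1$ and $\varepsilon_2$, it follows that $x_1^k \in \Delta_k$ for large $k$.

Fix such a $k$, and set $x^* = x^k$. Let $J$ be the boundary of the smaller triangle $\Delta_k \cap \{|\im y| > \frac1{10}\}$, which still contains $x_1^*$. In the case of the torus, (c) follows from \eqref{eq:sides} and Lemma \ref{lem:forbidden}. In the case of the sphere, the same argument applies except at the two points of $J$ where $\phi_1 = -1$ or $\phi_2 = -1$. We bypass each of them along a small semicircle, on which $0 < |1 + \phi_j| < \frac12$. The modified curve still surrounds $x_1^*$, and it satisfies (c) by Lemma \ref{lem:forbidden}(iii).
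\end{proof}

\section{The proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

We return to a general pared manifold $(N,A)$, and to the slice $\B$ determined by a component $S$ of $\partial N \setminus A$ and by a conformal structure $Y$ on the other components.

\begin{definition}
A point $\rho_\infty \in \overline{\B}$ is a \emph{comb point} if there exist an open neighborhood $W$ of $\rho_\infty$ in $\AH(N,A)$, pairwise disjoint sets $W_n$ that are both open and closed in $W$, and points $\rho_n \in W_n \cap \overline{\B}$ that converge to $\rho_\infty$.
\end{definition}

\begin{lemma}\label{lem:comb}
Let $\rho_\infty$ be a comb point. A subset of $\AH(N,A)$ that contains $\rho_\infty$ and all the $\rho_n$ is not locally connected at $\rho_\infty$. Every subset of $\AH(N,A)$ that contains $\B$ self-bumps at $\rho_\infty$.
\end{lemma}

\begin{proof}
The interior of any neighborhood $O \subset W$ of $\rho_\infty$ contains $\rho_n$ for all large $n$. For these $n$, the set $O \cap W_n$ is a neighborhood of $\rho_n \in \overline{\B}$, so it also meets $\B$. Thus, in both cases, the intersection of $O$ with the given subset meets infinitely many of the sets $W_n$, and it has infinitely many connected components.
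\end{proof}

\begin{theorem}\label{thm:main}
If $\xi(S) \geq 2$, then $\overline{\B}$ contains comb points, and every maximal cusp of $\B$ is a limit of comb points.
\end{theorem}

\begin{proof}
Maximal cusps exist by Lemma \ref{lem:pinchable}, so it suffices to prove the second assertion. Let $\rho_0 \in \B(P)$ be a maximal cusp.

\smallskip
\emph{Step 1: reduction to a model pair.}
Since $\xi(S) \geq 2$, the surface $S$ has a pants decomposition of the form $P' \sqcup \gamma$, where $\gamma = \{\gamma_1,\gamma_2\}$ lies in a single component $R$ of $S \setminus P'$ and $(R,\gamma)$ is a model pair. One can take for $R$ a twice-punctured torus if $S$ has positive genus, and a five-times-punctured sphere otherwise. By Corollary \ref{cor:closure}, we may assume that $P$ itself has this form.

Each component of $R \setminus \gamma$ is a thrice-punctured sphere in the conformal boundary of $\rho_0$. It is incompressible by the loop theorem, because its peripheral curves are parabolic. Hence the restriction of $\rho_0$ to $\pi_1 R$ is admissible, and we normalize it to be $\sigma_b$, with $b \in \C^2$.

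\smallskip
\emph{Step 2: a two-parameter family in $\overline{\B}$.}
Let $x^*$ and $J$ be given by Proposition \ref{prop:island}, for the orientation of the collar of $R$. We apply the results of Section \ref{sec:approx} to the pared manifold $(N, A \cup P')$ and to the surface $R$. The other components of $S \setminus P'$ are pairs of pants, so the corresponding slice is $\B(P')$, and $\rho_0$ is one of its maximal cusps.

By Lemma \ref{lem:extensions}(b), $\rho_0$ has an extension whose restriction to the collar is conjugate to $\sigma_{x^*}$. By Lemma \ref{lem:shapes}, its cusp shapes satisfy $x^* = b + 2\omega$. Proposition \ref{prop:twisting} and Corollary \ref{cor:closure} provide representations
\[
\rho_{(n_1,n_2)} \in \B(P') \subset \overline{\B},
\]
which converge to $\rho_0$ as $(n_1,n_2) \to \infty$.

For $\rho \in \AH(N,A)$ close to $\rho_0$, the equation $\tr^2 \rho(s_j) = 4\cos^2(\pi/z)$ has exactly two solutions $\pm z$ near $\infty$, unless $\rho(s_j)$ is parabolic. They are not real, because $\rho(s_j)$ is not elliptic. Let $z_j(\rho)$ be the solution whose imaginary part has the sign of $\im \omega_j$, and set $z_j(\rho) = \infty$ if $\rho(s_j)$ is parabolic. The functions
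\[
y_j(\rho) = b_j + 2 z_j(\rho) \in \C \cup \{\infty\}, \qquad j = 1,2,
\]
are continuous on a neighborhood of $\rho_0$ in $\AH(N,A)$. By Proposition \ref{prop:twisting},
\begin{equation}\label{eq:teeth}
y_j(\rho_{(n_1,n_2)}) - 2 n_j \longrightarrow x_j^* \qquad \text{as } (n_1,n_2) \to \infty .
\end{equation}

\smallskip
\emph{Step 3: the walls.}
We claim that there exist an open neighborhood $O$ of $\rho_0$ in $\AH(N,A)$ and $\varepsilon > 0$ such that
\begin{equation}\label{eq:walls}
\rho \in O \quad \text{and} \quad \operatorname{dist}\big(y_2(\rho), \, x_2^* + 2\Z\big) < \varepsilon \qquad \Longrightarrow \qquad y_1(\rho) \notin J + 2\Z .
\end{equation}
If not, by the compactness of $J$ we can find a sequence $\rho^k \to \rho_0$ in $\AH(N,A)$, integers $n_{j,k}$, and a point $x \in J \times \{x_2^*\}$ such that $y_j(\rho^k) - 2n_{j,k} \to x_j$ for $j = 1,2$. Choose representatives $\rho^k$ that converge to the normalized $\rho_0$. We have $z_j(\rho^k) \to \infty$ and $z_j(\rho^k) - n_{j,k} \to (x_j - b_j)/2$, so Lemma \ref{lem:powers} gives
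\[
\rho^k(s_1)^{-n_{1,k}} \to U(x_1 - b_1), \qquad \rho^k(s_2)^{-n_{2,k}} \to V(x_2 - b_2).
\]
The limits of the convergent sequences $h_k \in \rho^k(\pi_1 N)$ form a discrete and torsion-free group. This group contains the two elements above, as well as $\sigma_b(\pi_1 R)$. By \eqref{eq:subgroup}, it contains $\sigma_x(\pi_1 R)$. Hence $x \in \D$, which contradicts Proposition \ref{prop:island}(c) and proves the claim.

\smallskip
\emph{Step 4: conclusion.}
Let $\Delta$ be the bounded component of $\C \setminus J$, and let $K \subset O$ be an arbitrarily small compact neighborhood of $\rho_0$. By \eqref{eq:teeth} and Proposition \ref{prop:island}(b), we can fix an integer $m$ so large that, for every $n \geq m$, the point $\rho_n = \rho_{(n,m)}$ satisfies
\[
\rho_n \in K, \qquad |y_2(\rho_n) - 2m - x_2^*| \leq \varepsilon/2, \qquad y_1(\rho_n) \in \Delta + 2n .
\]
We define
\[
W = \{ \rho \in O \ : \ |y_2(\rho) - 2m - x_2^*| < \varepsilon \}, \qquad W_n = \{ \rho \in W \ : \ y_1(\rho) \in \Delta + 2n \}.
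\]
These sets are open in $\AH(N,A)$, and $\rho_n \in W_n$. By \eqref{eq:walls}, the set $W_n$ is also the preimage of $\overline{\Delta} + 2n$ under the restriction of $y_1$ to $W$, so it is closed in $W$.

Since $\Delta$ is bounded and $K$ is compact, we can pass to a subsequence along which the sets $W_n$ are pairwise disjoint and $\rho_n$ converges to some $\rho_\infty \in K \cap \overline{\B}$. The limit satisfies $|y_2(\rho_\infty) - 2m - x_2^*| \leq \varepsilon/2$, so it belongs to $W$. Therefore $\rho_\infty$ is a comb point in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $A$ be the union of the tori of $\partial N$, and let $S$ be a boundary component of genus at least two. Then $(N,A)$ is pared, $\AH(N,A) = \AH(N)$, and $\xi(S) \geq 3$. By Theorem \ref{thm:main} and Lemma \ref{lem:comb}, the space $\AH(N)$ is not locally connected.

If $M$ is convex co-compact, we take $N = M \cup \partial_\infty M$. Every slice $\B$ of $N$ is contained in the image of $\QD(M)$. Hence $\overline{\B} \subset \overline{\QD}(M)$, and Lemma \ref{lem:comb} gives the remaining assertions.
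\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:comb}, at every comb point $\B_Y$ self-bumps and $\overline{\B}_Y$ is not locally connected. In particular, comb points lie in $\partial \B_Y$. They are dense there, by Theorem \ref{thm:main} and by McMullen's theorem on the density of maximal cusps.

It remains to show that $\partial \B_Y$ is not locally connected at a comb point $\rho_\infty$. We view $\B_Y$ as a bounded domain of $\C^{3g-3+p}$. Assume that $\rho_\infty$ has arbitrarily small connected neighborhoods $C$ in $\partial \B_Y$. Given such a $C$, choose a small Euclidean ball $B$ centered at $\rho_\infty$ with $B \cap \partial \B_Y \subset C$. Starting from any point of $B \cap \overline{\B}_Y$, the segment towards $\rho_\infty$ stays in $B \cap \overline{\B}_Y$ until it first meets $\partial \B_Y$, and it does so at a point of $C$. Thus the sets $C \cup (B \cap \overline{\B}_Y)$ are arbitrarily small connected neighborhoods of $\rho_\infty$ in $\overline{\B}_Y$, which is a contradiction.
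\end{proof}

We conclude by observing that the combs have bounded volume. Recall that the dual volume of the convex core is $V_C^* = V_C - \frac12 \ell(\mu)$, where $V_C$ is its Riemannian volume and $\ell(\mu)$ is the length of its bending lamination.

\begin{corollary}\label{cor:volume}
Let $M$ be a convex co-compact hyperbolic $3$-manifold with incompressible boundary. For every sufficiently large $v$, the closure in $\AH(M)$ of the set $\{M' \in \QD(M) : V_C^*(M') \leq v\}$ is not locally connected.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:comb}, it is enough to show that, for large $v$, this closure contains all the points $\rho_n \in \B(P')$ of Step 4. The conformal structure induced by $\rho_n$ on $R$ does not depend on $n$, up to Dehn twists along $\gamma$. Hence $\gamma_1$ and $\gamma_2$ are the cores of relatively compact annuli in $R$ whose moduli do not depend on $n$.

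By the proof of Corollary \ref{cor:closure}, each $\rho_n$ is a limit of points of $\B$ whose conformal structure on $S$ is obtained by gluing arbitrarily small neighborhoods of the punctures determined by $P'$, and by twisting along $P'$. We can therefore choose these points so that every curve of $P$ is the core of an annulus of definite modulus, and so has uniformly bounded hyperbolic length. Their conformal structure on the other boundary components is $Y$. Consequently they form a set of finite Weil--Petersson diameter \cite{Brk03}. For incompressible boundary, the renormalized volume is Lipschitz with respect to the Weil--Petersson metric and it satisfies $V_C^* \leq V_R$ \cite{Sch13,BBB19}. So $V_C^*$ is bounded above on this set.
\end{proof}

\end{document}
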